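# The exact order of the o(log SNR) term in the capacity of Gaussian interference networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost all constant gains, the $K$-user complex Gaussian interference channel has sum capacity $\frac K2\log \mathrm{SNR}+o(\log\mathrm{SNR})$. We determine the order of the remainder. For every $K\ge3$ and almost all gains,
$$C_\Sigma=\frac K2\log\mathrm{SNR}-\Theta\Big((\log \mathrm{SNR})^{1-\frac1{(K-1)(K-2)}}\Big).$$
The same holds for real channels, with $K/4$ in place of $K/2$. The converse applies to arbitrary codes of arbitrary length. Output feedback, or finitely many relays, reduces the remainder to $O(1)$, so we also obtain the exact order of their benefit. Finally, we show that the Cadambe–Jafar scheme has the optimal dependence on channel diversity among vector space schemes, closing the gap left by Li and Özgür.

## 1. Introduction

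Let $\mathbb F$ be $\mathbb R$ or $\mathbb C$, and let $\nu=\dim_{\mathbb R}\mathbb F$. The $K$-user Gaussian interference channel with constant gain matrix $G=(g_{ij})\in\mathbb F^{K\times K}$ is
$$Y_i=\sum_{j=1}^K g_{ij}X_j+Z_i,\qquad i=1,\dots,K.$$
The noises are i.i.d. Gaussian with unit variance, and are circularly symmetric if $\mathbb F=\mathbb C$. Transmitter $i$ has average power $P$ and an independent message for receiver $i$. All nodes know $G$. Write $C_\Sigma(P)$ for the sum capacity. Logarithms have base 2, and throughout
$$K\ge3,\qquad M=(K-1)(K-2),\qquad N=M-1.$$

### 1.1 Previous results

Cadambe and Jafar showed that interference alignment achieves $K/2$ degrees of freedom over varying channels [1]. They then showed that relays, feedback and cooperation add only $o(\log P)$ to the capacity of a broad class of fully connected networks [2]. This leaves open how large the $o(\log P)$ terms really are.

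For almost every constant $G$, the best known asymptotic bounds are
$$\frac{\nu K}4\log P-o(\log P)\le C_\Sigma(P)\le\frac{\nu K}4\log P+O(1).$$
The upper bound is due to Høst-Madsen and Nosratinia [3]. The lower bound comes from the real interference alignment of Motahari, Oveis-Gharan, Maddah-Ali and Khandani [4], developed further in [5, 6]. Etkin and Ordentlich [7] proved a loss of order $\log P$ for rational gains, which form a null set.

Constant-gap approximations are known for two users [8]. Outside an outage set, they are also known for the two-user X channel [9] and for the symmetric $K$-user channel [10]. To my knowledge, it was not known for any $K\ge3$ whether the gap for a generic $G$ is bounded.

A related question concerns vector space alignment over $\ell$ generic fading states (defined in Section 8). Write the optimal degrees of freedom as $\frac K2(1-\varepsilon)$.

- The Cadambe–Jafar scheme gives $\varepsilon=O(N\ell^{-1/N})$ for large $\ell$ [12, eq. (2)].
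- For $K=3$, Bresler and Tse [11] showed that this order is optimal.
- For $K\ge4$, the best converses are due to Li and Özgür [12]. They are $\varepsilon\ge 1/(11\sqrt\ell)$, with 20 in place of 11 for block fading, and $\varepsilon\ge2^{-17}\min\{\ell^{-1/4},\,2^{(K-2)(K-3)/4}\ell^{-1/2}\}$.

### 1.2 New results

**Theorem 1.** For Lebesgue-almost every $G\in\mathbb F^{K\times K}$ there are $c_1,c_2,P_0>0$ such that, for all $P\ge P_0$,
$$c_1(\log P)^{1-1/M}\ \le\ \frac{\nu K}{4}\log P-C_\Sigma(P)\ \le\ c_2(\log P)^{1-1/M}.$$
The achievability holds with equal rates for all users.

The gap is therefore of order $(\log P)^{1/2}$ for three users, $(\log P)^{5/6}$ for four, and $(\log P)^{11/12}$ for five. To reach a fraction $1-\varepsilon$ of the degrees-of-freedom prediction, the SNR *in decibels* must be of order $\varepsilon^{-(K-1)(K-2)}$, whatever code is used.

An outage set does not restore a constant gap to $\frac{\nu K}4\log P$. If $G$ has a density, the probability that the gap is below any fixed constant tends to zero.

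The constants in Theorem 1 depend on $G$ and $K$. We do not determine a leading coefficient.

The next statement sharpens the conclusion of [2] for generic constant interference networks.

**Corollary 2 (feedback and relays).** Add to the network noiseless causal feedback of all outputs to all transmitters, or a fixed number $R\ge K^2$ of single-antenna relays of power $P$, or both. For almost all gains, the sum capacity becomes $\frac{\nu K}4\log P+O(1)$. The increase in capacity is thus $\Theta\big((\log P)^{1-1/M}\big)$.

Theorem 1 also determines every weighted sum capacity to the same precision.

**Corollary 3 (capacity region).** For almost every $G$ the following holds. Fix weights $w_i\ge0$ with sum 1, of which $k$ are positive. Over the capacity region,
$$\max\sum_i w_iR_i=\begin{cases}\frac\nu2 w_{\max}\log P+O(1),&w_{\max}\ge\frac12,\\[2pt] \frac\nu4\log P-\Theta\big((\log P)^{1-\frac1{(k-1)(k-2)}}\big),&w_{\max}<\frac12.\end{cases}$$

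**Theorem 4 (channel diversity).** Almost surely, every vector space scheme over $\ell$ fading states, with any coherence time, satisfies
$$\varepsilon\ge\frac1{6kd+3}\qquad\text{whenever }1\le k\le N,\quad d\ge1,\quad \binom{k+d}{k}\ge\ell .$$
In particular $\varepsilon\ge 1/(9N^2\ell^{1/N})$, so the optimal gap is $\Theta_K(\ell^{-1/N})$. Also $\varepsilon\ge1/(9\lceil\log\ell\rceil^2)$ for $2\le\ell\le2^N$.

### 1.3 Method

From a code we build a random vector $U$ and define the cost $f(a)=h(U+aU')-h(U)$, where $U'$ is an independent copy of $U$. Suppose the code is within $D$ of the degrees-of-freedom bound. Then the normalized cross gains have cost $O(D)$, while a direct gain has cost of order $\log P$.

The central step is Proposition 7. It says that an integer polynomial in the cross gains, with degree and coefficient length at most $d$, has cost only $O(dD)$. This holds although the polynomial has about $d^N$ terms. We prove it by using an alignment construction inside the converse, applied to many copies of $U$ at once.

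Polynomials with $d\asymp(\log P)^{1/M}$ approximate a direct gain to below the noise level. It follows that $D\gtrsim(\log P)^{1-1/M}$.

Besides standard information theory and algebra, we use two classical results from number theory, stated below as Facts A and B.

## 2. Normalization and typical gains

The cross links
$$(1,j)\ \ (j\ge2),\qquad (i,1)\ \ (i\ge2),\qquad (2,3)$$
form a spanning tree of the bipartite graph of receivers and transmitters. Assume all gains are nonzero. By rescaling inputs and outputs we can arrange
$$g_{1j}=g_{i1}=g_{23}=1\qquad(i,j\ge2).\tag{1}$$

Rescaling changes powers and noise variances by fixed factors. So the original capacity region at power $P$ lies between the regions of the normalized channel at powers $cP$ and $CP$. It suffices to prove Theorem 1 under (1).

Call the remaining $N$ cross gains $\lambda=(\lambda_1,\dots,\lambda_N)$, and write $\theta_i=g_{ii}$. For fixed gains on the tree, normalization multiplies each other gain by a nonzero constant. By Fubini's theorem, it suffices to treat almost every $(\lambda,\theta)$.

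Define the *size* of a nonzero integer polynomial by
$$\tau(p)=1+\deg p+\log\|p\|_1,$$
where $\|p\|_1$ is the sum of the absolute values of its coefficients. Put $\tau(0)=1$. Then
$$\tau(pq)\le\tau(p)+\tau(q),\qquad \tau(p_1+\dots+p_u)\le2\max_i\tau(p_i)+\log u.$$

**Fact A** (transcendence type). For almost every $\lambda\in\mathbb F^N$ there is $C$ such that
$$|p(\lambda)|\ge2^{-C\tau(p)^{N+1}}\quad\text{for every nonzero }p\in\mathbb Z[x_1,\dots,x_N].$$

This is due to Nesterenko [13] for $N=1$, to Amoroso [14] for $\mathbb C^N$, and to Mikhailov [15] for $\mathbb R^N$.

Call $\lambda$ *typical* if it satisfies this inequality and, in the complex case, $\lambda_1\notin\mathbb R$. Fix a typical $\lambda$ through Section 6.

Let $\Omega_d$ be the set of polynomials in $N$ variables with degree less than $d$ in each variable and coefficients in $\{0,\dots,2^d-1\}$. Then $|\Omega_d|=2^{d^M}$, and differences of its elements have size $O(d)$. Hence there is an integer $b\ge1$ such that, for all $d\ge1$ and all distinct $p,q\in\Omega_d$,
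$$|p(\lambda)|\le2^{bd-2},\qquad |p(\lambda)-q(\lambda)|\ge2^{-bd^M}.\tag{2}$$

## 3. An entropy inequality for polynomial dilates

Fix a block length $n$, and let $Z\in\mathbb F^n$ be standard noise. In Sections 3 and 5 we normalize information quantities. For a random element $V$ of $(\mathbb F^n)^r$, put
$$h(V)=\frac{h_{\rm diff}(V)-r\,h_{\rm diff}(Z)}{\nu n},$$
and divide mutual informations by $\nu n$. For $r=1$ this gives
$$h(Z)=0,\qquad h(aV)=h(V)+\log|a|,\qquad h(V)\le\tfrac12\log\big(\mathbb E\|V\|^2/n\big).$$
All entropies below are finite, because the variables have finite second moments and an independent nondegenerate Gaussian summand. **No constant will depend on $n$.**

Let $U=X+Z$, where $X$ is independent of $Z$ and has finite second moment. For $a\in\mathbb F$ define
$$f(a)=h(U+aU')-h(U)=I(U';U+aU')\ge0,$$
where $U'$ is an independent copy of $U$. Note that $f(0)=0$.

For a matrix $A\in\mathbb F^{r\times m}$ define
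$$F(A)=h(\mathbf U+A\mathbf V)-h(\mathbf U)=I(\mathbf V;\mathbf U+A\mathbf V),$$
where $\mathbf U$ and $\mathbf V$ consist of $r$ and $m$ copies of $U$, all independent.

The first lemma uses the standard arguments of entropy sumset calculus [16, 17].

**Lemma 5.**

1. $F(AB)\le F(A)+F(B)$ and $F(A)\le\sum_{i,j}f(A_{ij})$.
2. $f(aa')\le f(a)+f(a')$ and $f(a+a')\le f(a)+f(a')+2f(1)$.
3. $f(-1)\le2f(1)$.
4. For $a\ne0$, $f(1/a)=f(a)-\log|a|$. In particular $|a|\le2^{f(a)}$.

*Proof.* (1) Take independent tuples $\mathbf U,\mathbf V,\mathbf W$ of copies of $U$. Adding an independent summand does not decrease entropy. Together with data processing, this gives
$$\begin{aligned}h(\mathbf U+AB\mathbf W)&\le h(\mathbf U+A\mathbf V+AB\mathbf W)\\&=h(\mathbf U+A\mathbf V)+I\big(\mathbf W;\mathbf U+A(\mathbf V+B\mathbf W)\big)\\&\le h(\mathbf U+A\mathbf V)+F(B).\end{aligned}$$
This is the first inequality.

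For the second, use $h(\mathbf U+A\mathbf V)\le\sum_ih(U_i+\sum_jA_{ij}V_j)$. In row $i$, add the terms one at a time. By data processing, the $j$th term raises the entropy by at most $I(V_j;U_i+A_{ij}V_j)=f(A_{ij})$.

(2) Apply (1) to the product $aa'$ and to $a+a'=(1\ \ 1)\,(a\ \ a')^{\mathsf T}$.

(3) For independent copies $U,V,W$,
$$2h(U+W)\ge h(U+W,V+W)=h(U-V,V+W)\ge h(U-V)+h(W).$$

(4) We have $h(U+U'/a)=h(aU+U')-\log|a|$. The last assertion follows from $f(1/a)\ge0$. ∎

Applying these rules term by term charges separately for each monomial of a polynomial. The next lemma avoids this. Its essential feature is that the factor 3 does not depend on $s$.

**Lemma 6 (amortized interpolation).** For each $s\ge1$ there is a constant $C_s$, depending only on $s$, such that for all $c,t\in\mathbb F^s$,
$$f(c\cdot t)\le3\max_{z\in\{0,\dots,s+1\}^s}f(c\cdot z)+C_s\Big(1+f(1)+\sum_{i=1}^sf(t_i)\Big).$$
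Here $c\cdot t=\sum_i c_it_i$.

*Proof.* Put $\Delta=1+f(1)+\sum_if(t_i)$. Implied constants in this proof depend only on $s$. By Lemma 5, any fixed polynomial $q$ satisfies $|q(t)|\le2^{O(\Delta)}$. If $q$ has integer coefficients, then also $f(q(t))=O(\Delta)$.

Let $\mathcal H_j$ be the space of homogeneous polynomials of degree $j$ in $s$ variables. Put
$$m=\dim\mathcal H_s,\qquad r=\dim(\mathcal H_s\oplus\mathcal H_{s+1})=m\Big(1+\frac{2s}{s+1}\Big)<3m.$$

*Choice of interpolation points.* Consider the matrix with entries $(z-t)^\alpha$. Its rows are indexed by $z\in\{0,\dots,s+1\}^s$, and its $r$ columns by the multi-indices with $|\alpha|\in\{s,s+1\}$.

A polynomial of degree at most $s+1$ that vanishes on a translate of this grid is zero. So the matrix has rank $r$ for every $t\in\mathbb C^s$. Its $r\times r$ minors $q_J$ are therefore integer polynomials in $t$ with no common complex zero.

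By the Nullstellensatz, $1=\sum_Ju_Jq_J$ for some fixed polynomials $u_J$. Hence, at the given $t$, some minor $q$ satisfies
$$|q(t)|\ge2^{-O(\Delta)}.$$
Let $E$ be the corresponding square submatrix, with rows indexed by $z_1,\dots,z_r$. Lemma 5(4) gives $f(1/q(t))=O(\Delta)$. By Cramer's rule, every entry of $E$ and of $E^{-1}$ has cost $O(\Delta)$. The constants are uniform because only finitely many polynomials, determined by $s$, can occur.

*Factorization.* Let $B$ consist of the $m$ columns of $E$ with $|\alpha|=s$. Let $A$ consist of the corresponding $m$ rows of $E^{-1}$. We claim that
$$A\,\operatorname{diag}(c\cdot z_1,\dots,c\cdot z_r)\,B=(c\cdot t)\,I_m.\tag{3}$$

Apply the left side to the coefficient vector of $\varphi\in\mathcal H_s$. The matrix $B$ produces the values $\varphi(z_j-t)$. The diagonal matrix turns these into the values, at $w=z_j-t$, of the polynomial
$$(c\cdot t)\varphi(w)+(c\cdot w)\varphi(w)\in\mathcal H_s\oplus\mathcal H_{s+1}.$$
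The matrix $A$ interpolates this polynomial and returns its part of degree $s$, which is $(c\cdot t)\varphi$. This proves (3).

By independence, $F(aI_m)=mf(a)$. So (3) and Lemma 5(1) give
$$m\,f(c\cdot t)\le F(A)+\sum_{j=1}^rf(c\cdot z_j)+F(B)\le3m\max_zf(c\cdot z)+O(\Delta).\qquad∎$$

**Proposition 7 (cost is linear in size).** Let $x\in\mathbb F^k$ and $D\ge1$, and suppose $f(1),f(x_1),\dots,f(x_k)\le D$. Then every integer polynomial $p$ in $k$ variables satisfies
$$f(p(x))\le C\,D\,\tau(p),$$
where $C$ depends only on $k$.

*Proof.* Adjoin one more variable, with value 2, and write the coefficients of $p$ in binary. Since $f(2)\le4D$, we may replace $k$ by $k+1$ and $D$ by $4D$. The new polynomial has coefficients in $\{0,\pm1\}$ and degree less than $\tau(p)$ in each variable.

Let $T(j,H)$ be the maximum of $f(q(x))$ over integer polynomials $q$ with degree less than $4^j$ in each variable and coefficients of absolute value at most $H$. It suffices to show that $T(j,1)=O(4^jD)$.

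Binary expansion and Lemma 5 give $T(0,H)=O(D\log 2H)$.

For $j\ge1$, split such a polynomial as
$$q(x)=\sum_{\beta\in\{0,1,2,3\}^k}q_\beta(x)\,x^{4^{j-1}\beta},$$
where each $q_\beta$ has degree less than $4^{j-1}$ in each variable. Apply Lemma 6 with
$$s=4^k,\qquad c_\beta=q_\beta(x),\qquad t_\beta=x^{4^{j-1}\beta}.$$
By Lemma 5(2), $f(t_\beta)=O(4^jD)$. For each grid point $z$, the polynomial $\sum_\beta z_\beta q_\beta$ has coefficients bounded by $s(s+1)H$. Therefore
$$T(j,H)\le3\,T\big(j-1,\,s(s+1)H\big)+O(4^jD),$$
with an implied constant independent of $j$ and $H$. Iterating gives
$$T(j,1)\le O\big(3^j(j+1)D\big)+O\Big(D\sum_{i=0}^{j-1}3^i4^{j-i}\Big)=O(4^jD).\qquad∎$$

## 4. Approximating a direct gain by the cross gains

**Fact B** (Schnirelmann; see [18, Ch. 7]). For every $\sigma>0$ there is $k$ with the following property. If a set $S$ of positive integers satisfies $|S\cap[1,u]|\ge\sigma u$ for every integer $u\ge1$, then every positive integer is a sum of at most $k$ elements of $S$.

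**Lemma 8.** Let $\lambda$ be typical and let $\theta\in\mathbb F$ be arbitrary. For every integer $L\ge1$ there is $p\in\mathbb Z[x_0,\dots,x_N]$ with
$$\tau(p)=O(L^{1/M}),\qquad |\theta-p(\tfrac12,\lambda)|=O(2^{-L}).$$
The constants depend only on $\lambda$ and $\theta$.

*Proof.* Put $\mathcal A(u)=\{p(\frac12,\lambda):\tau(p)\le u\}$. The *level* of a number $a\ne0$ is the integer $j$ with $2^{-j-1}<|a|\le2^{-j}$.

*Step 1: many levels occur.* If the nonzero differences of a finite set in $\mathbb F$ have at most $k$ distinct levels, then the set has at most $16^k$ points. To see this, let $j$ be the level of its diameter. Enclose the set in a square of side $2^{-j}$ in $\mathbb C$, and cut the square into 16 equal squares. No piece contains a difference of level $j$, so induction on $k$ applies.

By (2), the set $\{2^{-bd}p(\lambda):p\in\Omega_d\}$ has $2^{d^M}$ points. Its nonzero differences lie in $\mathcal A(Cd)$ for a constant $C\ge2$, and their levels lie in $[1,2bd^M]$. Thus at least $d^M/4$ integers in $[1,2bd^M]$ are levels of elements of $\mathcal A(Cd)$.

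*Step 2: all levels occur, up to a bounded error.* Let $S$ consist of all integers greater than $L$, together with the levels in $[1,L]$ of elements of $\mathcal A(CL^{1/M})$. The number $\frac12$ shows that $1\in S$.

For $2b\le u\le L$, apply Step 1 with the largest $d$ such that $2bd^M\le u$. It gives
$$|S\cap[1,u]|\ge\frac{u}{2^{M+3}b}.$$
The same bound holds for $u<2b$ because $1\in S$. It extends to $u>L$ by the definition of $S$.

By Fact B, each $j\in[1,L]$ is a sum of at most $k$ elements of $S$, where $k$ does not depend on $L$. These elements are at most $L$, so they are levels. Multiplying the corresponding numbers gives
$$a_j\in\mathcal A(kCL^{1/M}),\qquad 2^{-j-k}<|a_j|\le2^{-j}.$$
Put $a_0=1$.

*Step 3: greedy expansion.* Let $\Lambda=\mathbb Z$ in the real case and $\Lambda=\mathbb Z+\mathbb Z\lambda_1$ in the complex case. This is a lattice in $\mathbb F$, with some covering radius $R$.

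Start with $r_0=\theta$. For $j=0,\dots,L$, choose $c_j\in\Lambda$ within $R$ of $r_j/a_j$, and put $r_{j+1}=r_j-c_ja_j$. Then $|r_{j+1}|\le R2^{-j}$. Consequently $|c_j|\le|\theta|+R(2^{k+1}+1)$, so the $c_j$ lie in a fixed finite subset of $\Lambda$.

The sum $\sum_{j=0}^Lc_ja_j$ is within $R2^{-L}$ of $\theta$. It is the value of a polynomial of size $O(L^{1/M}+\log L)=O(L^{1/M})$. ∎

## 5. Proof of Theorem 1: the converse

The proof applies to every typical $\lambda$ and all nonzero direct gains. Put $L=\frac12\log P$ and assume $L\ge1$.

Let $X_1,\dots,X_K\in\mathbb F^n$ be independent with $\mathbb E\|X_j\|^2\le nP$. Let $r_i=I(X_i;Y_i)$, normalized as in Section 3. By Fano's inequality, it suffices to prove, for large $L$ and uniformly in $n$ and the inputs, that
$$\sum_ir_i\le\frac{KL}2-cL^{1-1/M}.\tag{4}$$
Define
$$D=1+\max\Big\{0,\ \frac{KL}2-\sum_ir_i\Big\}.$$

**Step 1: signals and interference have entropy $L/2+O(D)$.** Let $U_j=X_j+Z_j'$ with fresh independent standard noises, and let $S_i=\sum_{j\ne i}g_{ij}U_j$.

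For $V$ independent of $Z$ and $\sigma\ge\sigma'>0$,
$$0\le h(V+\sigma Z)-h(V+\sigma'Z)\le\log(\sigma/\sigma').$$
The upper bound is the data processing inequality $I(V;V+\sigma Z)\le I(V;V+\sigma'Z)$. So changing a noise variance by a fixed factor changes these entropies by $O(1)$, and
$$r_i=h(\theta_iU_i+S_i)-h(S_i)+O(1).\tag{5}$$

For $i\ne j$ we have
$$r_i\le L-h(S_i)+O(1),\qquad r_j\le h(U_j)+O(1),\qquad h(U_j)\le h(S_i)+O(1).\tag{6}$$
The first bound uses (5) and the power constraint. The second follows by removing the interference at receiver $j$. The third holds because $g_{ij}U_j$ is an independent summand of $S_i$.

Adding the three bounds gives
$$r_i+r_j\le L+C.\tag{7}$$
The nonnegative slacks in (7), summed over all pairs, total $(K-1)(KL/2-\sum_i r_i)+O(1)=O(D)$. Hence $r_i+r_j=L+O(D)$ for every pair. Since $K\ge3$, this forces $r_i=L/2+O(D)$ for every $i$. Now (6) gives
$$h(U_j)=L/2+O(D),\qquad h(S_i)=L/2+O(D).\tag{8}$$

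**Step 2: cross gains are cheap, and a direct gain is expensive.** Write $\rho(V,W)=h(V+W)-h(V)$, always evaluated on independent copies. It is unchanged when both arguments are multiplied by the same nonzero scalar. It also satisfies the triangle inequality
$$\rho(V,W)\le\rho(V,T)+\rho(T,W),$$
because $h(V+W)\le h(V+T+W)\le h(V+T)+I(W;T+W)$.

For distinct $i,j,k$, equation (8) gives
$$\rho(g_{ij}U_j,g_{ik}U_k)\le h(S_i)-h(g_{ij}U_j)=O(D).\tag{9}$$
By (1), receiver 1 yields $\rho(U_j,U_k)=O(D)$ for distinct $j,k\ge2$. Receiver 2 yields the same for $\{j,k\}=\{1,3\}$. By the triangle inequality, $\rho(U_j,U_k)=O(D)$ for all $j,k$, including $j=k$.

Let $f$ be the cost function of $U=U_1$, so that $f(a)=\rho(U_1,aU_1)$. For distinct $i,j\ge2$, equations (1) and (9) give
$$f(g_{ij})\le\rho(U_1,g_{ij}U_j)+\rho(U_j,U_1)=O(D).$$
Also $f(\frac12)\le f(2)\le4f(1)$. Hence
$$f(1),\ f(\tfrac12),\ f(\lambda_1),\dots,f(\lambda_N)=O(D).\tag{10}$$

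On the other hand, (5) and data processing give
$$r_1\le\rho(U_2,\theta_1U_1)+O(1)\le\rho(U_2,U_1)+f(\theta_1)+O(1).$$
Therefore
$$f(\theta_1)\ge L/2-O(D).\tag{11}$$

**Step 3: comparison.** By Lemma 8, applied with $\lceil L\rceil$, we can write $\theta_1=p(\frac12,\lambda)+\eta$ with $\tau(p)=O(L^{1/M})$ and $|\eta|=O(P^{-1/2})$.

Proposition 7 and (10) give $f(p(\frac12,\lambda))=O(DL^{1/M})$. By data processing,
$$f(\eta)\le I(U';Z+\eta U')\le\tfrac12\log\big(1+|\eta|^2(P+1)\big)=O(1).$$
So $f(\theta_1)=O(DL^{1/M})$ by Lemma 5(2). Comparing with (11) gives $D\ge c'L^{1-1/M}$. For large $L$ this implies (4). ∎

## 6. Proof of Theorem 1: achievability

From here on, entropies are unnormalized. We use monomial constellations as in [1, 4]. Degree is balanced against coefficient length, as in the Konyagin–Łaba construction for sums of transcendental dilates (see [19]).

The unspecified constant in Fact A could cost a constant fraction of the rate. We avoid this by superposing a fixed number of constellations with generic weights. The averaging argument is of the kind used for Marstrand's projection theorem.

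**The inputs.** Put $J=\nu b2^M+1$ and $Q=2^{2Jd^M/\nu}$. Let
$$W=(p_1(\lambda),\dots,p_J(\lambda)),$$
where $p_1,\dots,p_J$ are independent and uniform on $\Omega_d$. Each user's input is an independent copy of
$$X=Q\,\xi\cdot W.$$
The vector $\xi\in\mathbb F^J$ will be chosen below with $\|\xi\|\le1$. In this section $\|\cdot\|$ is the maximum norm.

By (2), $|X|^2\le P_d:=(QJ2^{bd})^2$. For $P\ge P_d$, i.i.d. random coding achieves the rates $I(X_i;Y_i)$ simultaneously.

**The interference has small entropy.** Each cross gain is 1 or a coordinate of $\lambda$. So the interference at a receiver has the form $Q\sum_{k=1}^J\xi_kq_k(\lambda)$. Each $q_k$ has degree at most $d$ in each variable and integer coefficients in $[0,K2^d)$. Counting these polynomials gives
$$h(Y_i\mid X_i)\le J(d+1)^N(d+\log K)+O(1)=Jd^M+O(d^N).\tag{12}$$

**An energy estimate.** Let $w$ be the difference of two independent copies of $W$. We claim that, uniformly in $d$,
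$$\mathbb E\big[\|w\|^{-\nu}\,\mathbf 1_{w\ne0}\big]=O(1).\tag{13}$$

Let $1\le e\le d$ and $\delta_e=2^{-be^M-1}$. A uniform element of $\Omega_d$ is the sum of a uniform element of $\Omega_e$ and an independent remainder. (Take the lowest $e$ bits of the coefficients of the monomials with all degrees below $e$.)

By (2), an open ball of radius $\delta_e$ contains at most one value $p(\lambda)$ with $p\in\Omega_e$. The $J$ coordinates of $w$ are independent, so
$$\Pr(\|w\|<\delta_e)\le2^{-Je^M}.$$
Also, $w\ne0$ implies $\|w\|\ge\delta_d$. The left side of (13) is therefore at most
$$\delta_1^{-\nu}+\sum_{e=1}^{d-1}2^{-Je^M}\delta_{e+1}^{-\nu}\le\delta_1^{-\nu}+4\sum_{e\ge1}2^{-e^M}.$$
Here we used $(e+1)^M\le2^Me^M$ and the choice of $J$. This proves (13).

**The output has large entropy.** Let $\psi$ be the density of $\theta X+X'+Z$, where $X'$ is an independent copy of $X$. Let $\phi$ be the density of the difference of two independent noises. Then
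$$\Phi_d(\xi,\theta):=\int\psi^2=\mathbb E\,\phi\big(Q(\theta\,\xi\cdot w+\xi\cdot w')\big),$$
where $w'$ is an independent copy of $w$.

Average this over $\xi$ uniform in $\{\|\xi\|\le1\}$ and $\theta$ uniform in a fixed ball. For fixed $w\ne0$, the variable $\xi\cdot w$ has density $O(\|w\|^{-\nu})$ and modulus at most $J\|w\|$. There are three cases.

- If $w\ne0$, averaging over $\theta$ gives $O(\min\{1,|Q\,\xi\cdot w|^{-\nu}\})$, since $\phi$ is bounded and integrable. Averaging next over $\xi$ gives
$$O\big((Q\|w\|)^{-\nu}\log(2+QJ\|w\|)\big)=O\big(d^MQ^{-\nu}\|w\|^{-\nu}\big).$$
- If $w=0$ and $w'\ne0$, averaging over $\xi$ gives $O(Q^{-\nu}\|w'\|^{-\nu})$.
- The event $w=w'=0$ has probability $2^{-2Jd^M}=Q^{-\nu}$.

By (13), the average of $\Phi_d$ is $O(d^MQ^{-\nu})$. Apply Markov's inequality and the Borel–Cantelli lemma, and exhaust $\mathbb F$ by countably many balls. For almost every $(\xi,\theta)$ we obtain
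$$\Phi_d(\xi,\theta)\le d^{M+2}Q^{-\nu}\quad\text{for all large }d.$$
By Fubini's theorem, we can fix $\xi$ so that this holds for almost every $\theta$. We may then assume that it holds for $\theta_1,\dots,\theta_K$.

By (1), every receiver has an interferer with gain 1. Dropping the other interferers and applying Jensen's inequality gives
$$h(Y_i)\ge h(\theta_iX+X'+Z)\ge-\log\Phi_d(\xi,\theta_i)\ge2Jd^M-O(\log d).$$
Together with (12), this gives $I(X_i;Y_i)\ge Jd^M-O(d^N)$.

Given a large $P$, choose $d$ with $P_d\le P<P_{d+1}$. Then $\frac\nu4\log P=Jd^M+O(d^N)$. So every user achieves
$$\frac\nu4\log P-O\big((\log P)^{N/M}\big).$$
Since $N/M=1-1/M$, Theorem 1 follows. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 2.** The new ingredient is Theorem 1. The rest uses the converse argument of [2, 3] and standard zero-forcing. We include both to verify the $O(1)$ precision.

*Upper bound.* Let $W_i$ be the messages, and let $\mathbf Y(t)$ list all signals received at time $t$, including those at relays. Given $W_2,\dots,W_K$ and $\mathbf Y^{t-1}$, every input at time $t$ except $X_1(t)$ is known.

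Since $g_{21}\ne0$, we can subtract a fixed multiple of $Y_2(t)$ from each other received signal so as to cancel $X_1(t)$. What remains is a known term plus Gaussian noise of fixed variance. Hence
$$h(\mathbf Y(t)\mid W_2,\dots,W_K,\mathbf Y^{t-1})\le h(Y_2(t)\mid W_2,Y_2^{t-1})+O(1).$$
Fano's inequality now gives
$$\begin{aligned}nR_1&\le I(W_1;\mathbf Y^n\mid W_2,\dots,W_K)+o(n)\le h(Y_2^n\mid W_2)+O(n),\\ nR_2&\le h(Y_2^n)-h(Y_2^n\mid W_2)+o(n).\end{aligned}$$
Thus $R_1+R_2\le\frac\nu2\log P+O(1)$. The same holds for every pair, and summing over pairs gives the upper bound.

*Achievability.* Use two time slots. In the first, the sources send a vector $x$ of independent Gaussian code symbols of power $cP$.

With feedback, all sources learn $y=Gx+z$. In the second slot they jointly send $G^{-2}y$.

With relays, relay $r$ hears $u_r^{\mathsf T}x$ plus noise and reaches the receivers through a gain vector $v_r$. For almost all gains, $K^2$ of the matrices $v_ru_r^{\mathsf T}$ form a basis of $\mathbb F^{K\times K}$. Indeed, the relevant determinant is a polynomial that is nonzero when these are the matrix units. In the second slot the relays forward their signals with amplifications $a_r$ satisfying $\sum_ra_rv_ru_r^{\mathsf T}=I$.

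In both cases, receiver $i$ obtains $x_i$ plus Gaussian noise of bounded variance. The power constraints hold for small $c$ and large $P$. So each user achieves $\frac\nu4\log P-O(1)$. Subtracting the capacity given by Theorem 1 completes the proof. ∎

**Proof of Corollary 3.** Users of weight zero may be silenced. For almost every $G$, Theorem 1 holds for every principal submatrix of size at least 3. Let $w_1=w_{\max}$. By (7), every achievable tuple satisfies $R_i+R_j\le B:=\frac\nu2\log P+O(1)$.

If $w_1\ge\frac12$, then
$$\sum_iw_iR_i=\sum_{j\ge2}w_j(R_1+R_j)+(2w_1-1)R_1\le w_1B.$$
Serving user 1 alone attains this up to $O(1)$.

If $w_1<\frac12$, then $k\ge3$, and the equal-rate scheme gives achievability. For the converse, write $w_i=\eta+w_i'$ on the $k$ active users. Choose $\eta>0$ so small that $w_i'\ge0$ and $2\max_iw'_i\le\sum_iw_i'$.

If one rate exceeds $B/2$ by $u>0$, then all the others are at most $B/2-u$. It follows that $\sum_iw_i'R_i\le\frac B2\sum_iw_i'$. Adding $\eta$ times the converse of Theorem 1 for the $k$ active users gives the claim. ∎

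## 8. Channel diversity: proof of Theorem 4

We use the model of [12]. Let $T\ge1$ be the coherence time and put $n=\ell T$. The channel matrices are
$$G_{ij}=\operatorname{diag}\big(g_{ij}^{(1)},\dots,g_{ij}^{(\ell)}\big)\otimes I_T,$$
where the $\ell K^2$ gains have a joint density. A vector space scheme consists of subspaces $V_i\subseteq\mathbb F^n$, each of dimension $v=(1-\varepsilon)n/2$, such that
$$G_{ii}V_i\cap \mathcal I_i=\{0\},\qquad\text{where } \mathcal I_i=\sum_{j\ne i}G_{ij}V_j.$$
It achieves $\frac K2(1-\varepsilon)$ degrees of freedom.

In this setting, Proposition 7 has an analogue with constant 1. The proof uses the classical linearization of a polynomial by generalized Clifford matrices (see [20]).

**Lemma 9.** Let $\Lambda_1,\dots,\Lambda_k$ be commuting operators on $\mathbb F^n$, and let $V$ be a subspace with
$$\dim(V+\Lambda_1V+\dots+\Lambda_kV)\le\dim V+\delta.$$
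If $d\ge1$ and $p$ is a polynomial of degree at most $d$, then
$$\dim\big(V+p(\Lambda)V\big)\le\dim V+d\delta.$$

*Proof.* After complexifying, we may assume $\mathbb F=\mathbb C$. Write
$$p=\sum_{u=1}^s\prod_{j\in\mathbb Z/d}a_{u,j},$$
where each $a_{u,j}$ is a polynomial of degree at most 1. Let $\omega$ be a primitive $d$th root of unity. Define matrices of size $m=d^s$, with polynomial entries, by
$$\Gamma_ue_\gamma=\omega^{\gamma_1+\dots+\gamma_{u-1}}\,a_{u,\gamma_u}\,e_{\gamma+\mathbf 1_u},\qquad\gamma\in(\mathbb Z/d)^s.$$
Here $e_\gamma$ are the basis vectors, and $\mathbf 1_u$ is the $u$th unit vector of $(\mathbb Z/d)^s$.

Then $\Gamma_u^d=\big(\prod_ja_{u,j}\big)I_m$, and $\Gamma_{u'}\Gamma_u=\omega\,\Gamma_u\Gamma_{u'}$ for $u<u'$. By the $q$-binomial theorem, $BA=\omega AB$ implies $(A+B)^d=A^d+B^d$. By induction on the number of summands, $\Gamma=\sum_u\Gamma_u$ satisfies $\Gamma^d=p\,I_m$.

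Substitute the operators $\Lambda_i$ for the variables, and put $W=V^{\oplus m}$. The entries of $\Gamma$ have degree at most 1, so $\Gamma W\subseteq W+E$ for some subspace $E$ with $\dim E\le m\delta$. Hence
$$\big(p(\Lambda)V\big)^{\oplus m}=\Gamma^dW\subseteq W+E+\Gamma E+\dots+\Gamma^{d-1}E.$$
Compare dimensions and divide by $m$. ∎

**Proof of Theorem 4.** Normalize each fading state as in (1). Let $\Lambda_1,\dots,\Lambda_N$ be the remaining cross matrices, and put $e=\varepsilon n$. The decoding condition gives $\dim\mathcal I_i\le n-v=v+e$.

Take $V=\mathcal I_1$. We have three facts.

- For each $j\ge2$, $V_j$ is a subspace of $V$ of codimension at most $e$.
- Since $V_1+V_3\subseteq\mathcal I_2$, adding $V_1$ to $V$ adds at most $e$ dimensions.
- If $\Lambda_a=G_{ij}$, then $V_1+\Lambda_aV_j\subseteq\mathcal I_i$. So adding $\Lambda_aV$ to $V_1$ adds at most $2e$ dimensions.

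Thus Lemma 9 applies to $\Lambda_1,\dots,\Lambda_k$ with $\delta=(2k+1)e\le3ke$.

Suppose $\binom{k+d}k\ge\ell$. For almost every choice of $\ell$ points of $\mathbb F^k$, polynomials of degree at most $d$ take arbitrary prescribed values at these points. This is because the evaluation determinant of $\ell$ distinct monomials is a nonzero polynomial in the points. So, almost surely, $G_{22}=p(\Lambda_1,\dots,\Lambda_k)$ for some $p$ of degree at most $d$.

The decoding condition at receiver 2 gives $G_{22}V_2\cap V_3=\{0\}$. Therefore
$$2v\le\dim(V+G_{22}V)\le v+e+3kde.$$
Substituting $v=(1-\varepsilon)n/2$ and $e=\varepsilon n$ gives $\varepsilon\ge1/(6kd+3)$.

For the first special case, take $k=N$ and $d=\lfloor N\ell^{1/N}\rfloor$, and use $\binom{N+d}{N}\ge(1+d/N)^N$. The matching achievability is [12, eq. (2)], tensored with $I_T$. For the second, take $k=d=\lceil\log\ell\rceil$ and use $\binom{2k}k\ge2^k$. ∎
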